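# On the third moment of a Maass form

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $f_1,f_2,\dots$ be an orthonormal basis of real valued Hecke–Maass cusp forms for $\Gamma=SL_2(\mathbb Z)$, with Laplace eigenvalues $\frac14+t_j^2$, $t_j>0$, and Hecke eigenvalues $\lambda_j(n)$. By Watson's formula [21], an exact form of the theorem of Harris and Kudla [4], the third moment
$$\int_{\Gamma\backslash\mathfrak H}f_j(z)^3\,d\mu(z),\qquad d\mu=y^{-2}dx\,dy,\tag{0.1}$$
is nonzero if and only if the triple product $L$-function
$$L(s,f_j\otimes f_j\otimes f_j)=L(s,\mathrm{Sym}^3f_j)\,L(s,f_j)^2\tag{0.2}$$
is nonzero at $s=\frac12$. One expects this for essentially all even forms. Upper bounds for (0.1) and its weighted versions are given in [21], [7], [8], [9]. As far as we know, it has remained open whether (0.1) is nonzero for infinitely many $j$.

The two factors in (0.2) have been treated separately. Liu [15] showed that $L(\frac12,f_j)\ne0$ for a positive proportion of $j$. Hoffstein, Jung and Lee [5], using the cubic theta function and work of Ginzburg, Jiang and Rallis [3], found infinitely many nonzero central values of symmetric cubes over $\mathbb Q(\sqrt{-3})$. Over $\mathbb Q$, Huang and Södergren [9] recently evaluated the first moment of $L(\frac12,\mathrm{Sym}^3f_j)$ and obtained $\gg T^{10/9-\epsilon}$ nonzero values with $t_j\le T$. Since there are about $T^2/12$ forms in this range, these results do not produce forms for which both factors are nonzero.

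We settle the question by averaging a period, which is a square root of a central value, instead of the central value itself. Let $\chi$ be the quadratic character of $K=\mathbb Q(\sqrt{-3})$.

**Theorem A.** *For $\epsilon>0$ and $T$ large, there are $\gg_\epsilon T^{9/10-\epsilon}$ forms $f_j$ with $t_j\le T$ and*
$$L_j:=L(\tfrac12,\mathrm{Sym}^3f_j)\,L(\tfrac12,f_j)\,L(\tfrac12,f_j\otimes\chi)\ne0.\tag{0.3}$$
*For each of them, $L(\frac12,f_j\otimes f_j\otimes f_j)$ and the third moment* (0.1) *are nonzero.*

The period $\mathcal P_j$ in question, defined in (1.2), is the integral of $f_j$ against its own base change to $K$. For $T\ge1$, put
$$w_T(t)={}_2F_1\big(\tfrac1{12}+\tfrac{it}2,\tfrac1{12}-\tfrac{it}2;\tfrac12;1-T^{-2}\big).\tag{0.4}$$
This positive weight offsets the exponential decay of $\mathcal P_j$ in the range $t_j\ll T$.

**Theorem B.**
$$\sum_j\lambda_j(3)\,\mathcal P_j\,w_T(t_j)=2^{2/3}\,3^{-5/2}\,T^{4/3}+O_\epsilon(T^{2/3+\epsilon}).$$

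The proof is of seesaw type. We restrict the theta kernel for base change, due to Asai [1] and Friedberg [2], to the diagonal $SL_2$, and compute its integral in two ways. The spectral expansion gives the $\mathcal P_j$. On the other hand, under the diagonal $SL_2$ the Weil representation factors into one attached to $\mathrm{Sym}^3:SL_2\to Sp_4$ and one attached to a binary quadratic space. For our field $K$ this space is split, so the integral unfolds.

The Weil representations attached to $\mathrm{Sym}^3$ and to cubic algebras, with their cubic exponential sums, occur in the relative trace formulas of Mao and Rallis [16], [17]. Unfolding a product of theta functions by a change of polarization is also the method of Nelson [18].

In §1 we relate $\mathcal P_j$ to $L_j$. The theta integral is defined in §2 and computed in §§3–5, and the theorems are proved in §6. A calculation with the Casimir operator is left to the appendix.

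## §1. The twisted triple product period

Write $e(x)=e^{2\pi ix}$, $\omega=e(1/3)$, $\mathcal O=\mathbb Z[\omega]$ and $\mathfrak p=(\sqrt{-3})$. Let $N$ and $\mathrm{tr}$ be the norm and trace from $\mathbb C$ to $\mathbb R$. We set $\chi(x)=0$ for $x\notin\mathbb Z$. Let
$$f_j(z)=\sum_{n\ne0}\rho_j(n)\sqrt y\,K_{it_j}(2\pi|n|y)\,e(nx),$$
and let $\pi_j$ be the representation generated by $f_j$. It is not dihedral, so its base change $\pi_{j,K}$ is cuspidal. On hyperbolic space $\mathbb C\times\mathbb R_{>0}$, the spherical vector of $\pi_{j,K}$ is
$$F_j(x,r)=\sum_{0\ne\beta\in\mathcal O}\Big(\sum_{d\ge1,\ d\mid\beta}\chi(d)\,\lambda_j\big(\tfrac{N\beta}{d^2}\big)\Big)\,r\,K_{2it_j}\Big(\frac{4\pi|\beta|r}{\sqrt3}\Big)\,e\Big(\mathrm{tr}\,\frac{\beta x}{\sqrt{-3}}\Big).\tag{1.1}$$
We regard $\mathfrak H$ as the subspace where $x$ is real, and put
$$\mathcal P_j=\rho_j(1)\int_{\Gamma\backslash\mathfrak H}F_j(z)\,f_j(z)\,d\mu(z).\tag{1.2}$$
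Since $F_j$ is even in $x$, we have $\mathcal P_j=0$ for odd $f_j$.

**Proposition 1.1.** $\ \mathcal P_j\ll_\epsilon t_j^{-1/2+\epsilon}\,e^{-\pi t_j/2}\,|L_j|^{1/2}$. *In particular, $\mathcal P_j\neq0$ implies $L_j\ne0$.*

*Proof.* Assume that $f_j$ is even, and write $t=t_j$. We apply Ichino's formula ([10], Theorem 1.1) to the algebra $K\times\mathbb Q$ and the representation $\pi_{j,K}\otimes\pi_j$. The Asai parameter of $\pi_{j,K}$ is $\mathrm{Sym}^2\pi_j\oplus\chi$, so the central value which occurs is $L_j$. The formula reads
$$\frac{\big|\int F_jf_j\,d\mu\big|^2}{\|F_j\|^2}=C\,\frac{L_j^{(3)}}{L^{(3)}(1,\mathrm{Ad}\,\pi_{j,K})\,L^{(3)}(1,\mathrm{Ad}\,\pi_j)}\;\alpha_3\,\alpha_\infty.\tag{1.3}$$
Here $C$ is an absolute constant, the superscript omits the Euler factors at $3$, and $\alpha_v$ is the integral over $PGL_2(\mathbb Q_v)$ of the product of the zonal spherical functions of $\pi_{j,K}$ and $\pi_j$.

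By Kim and Shahidi [13], $\pi_j$ satisfies the Ramanujan bound with exponent $\vartheta=\frac5{34}<\frac16$. Hence the omitted Euler factors are bounded above and below, and $\alpha_3\ll\sum_{n\geq0}(n+1)^2\,3^{-n(1/2-3\vartheta)}\ll1$.

Next, $\alpha_\infty$ is a constant multiple of $t^{-1}\int_0^\infty\sin(2tr)\,P_\nu(\cosh r)\,dr$, where $P_\nu$ is the Legendre function and $\nu=-\frac12+it$. For $\mathrm{Re}\,p>-\frac12$,
$$\int_0^\infty e^{-pr}P_\nu(\cosh r)\,dr=\frac{\Gamma(\frac{p-\nu}2)\,\Gamma(\frac{p+\nu+1}2)}{2\,\Gamma(\frac{p-\nu+1}2)\,\Gamma(\frac{p+\nu+2}2)}.$$
Indeed, both sides are asymptotic to $1/p$ as $p\to\infty$, and both satisfy the recurrence
$$(p-\nu)(p+\nu+1)\,Y(p+1)=(p-\nu-1)(p+\nu)\,Y(p-1),$$
the left side by Legendre's equation. Taking $p=\pm2it$ and using Stirling's formula, we find $\alpha_\infty\ll t^{-2}$.

Finally, Rankin–Selberg theory gives
$$\|F_j\|^2\asymp|\Gamma(1+2it)|^2L(1,\mathrm{Ad}\,\pi_{j,K}),\qquad|\rho_j(1)|^2\asymp e^{\pi t}/L(1,\mathrm{Ad}\,\pi_j),$$
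and $L(1,\mathrm{Ad}\,\pi_j)\gg t^{-\epsilon}$ by [6]. ∎

The symmetric cube is automorphic [13], with analytic conductor $\asymp t_j^4$. The convexity bound, which holds unconditionally [14], is thus
$$L(\tfrac12,\mathrm{Sym}^3f_j)\ll t_j^{1+\epsilon}.\tag{1.4}$$
In particular, $e^{\pi t_j/2}\,\mathcal P_j$ grows at most polynomially in $t_j$.

## §2. The Weil representation and the theta integral

Let $V$ be the real vector space of Hermitian forms
$$X(p,q)=c|p|^2+\mathrm{tr}(\bar\nu p\bar q)+A|q|^2,\qquad X=(A,\nu,c)\in\mathbb R\times\mathbb C\times\mathbb R.$$
We give it the quadratic form $Q(X)=(N\nu-Ac)/3$, of signature $(3,1)$. Let $G=SL_2(\mathbb R)$. The group $G\times SL_2(\mathbb C)$ acts on the Schwartz space of $V$, the first factor by the Weil representation and the second by $h\varphi(X)=\varphi(X\circ h)$. Put
$$h_{x,r}=\begin{pmatrix}\sqrt r&x/\sqrt r\\0&1/\sqrt r\end{pmatrix},$$
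and $g_\tau=h_{u,v}$ for $\tau=u+iv\in\mathfrak H$. Then
$$(g_\tau,h_{x,r})\varphi(X)=v\,e(uQ(X))\,\varphi\big(\sqrt v\,X(x,1)/r,\ \sqrt v\,(\nu+cx),\ \sqrt v\,cr\big).\tag{2.1}$$

A form $X$ in the lattice $\mathbb Z\times\mathcal O\times\mathbb Z$ reduces modulo $\mathfrak p$ to a binary quadratic form over $\mathbb F_3$. If the reduction is $\alpha$ times the square of a nonzero linear form, put $\varepsilon(X)=\chi(\alpha)$. For all other $X\in V$, put $\varepsilon(X)=0$.

**Lemma 2.1.** *The distribution $\theta^1(\varphi)=\sum_X\varepsilon(X)\varphi(X)$ is invariant under $\Gamma\times SL_2(\mathcal O)$.*

*Proof.* Invariance under $SL_2(\mathcal O)$ is clear. Since $Q$ is integral on the support of $\varepsilon$, we also have invariance under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\in\Gamma$.

The dual of our lattice for the bilinear form $(\ ,\ )$ of $Q$ is the kernel of reduction. For $X'$ in the lattice,
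$$\sum_{X\bmod\mathfrak p}\varepsilon(X)\,e((X,X'))=\sum_{w\in\mathbb P^1(\mathbb F_3)}\ \sum_{\alpha=\pm1}\chi(\alpha)\,e\big(-\alpha X'(w)/3\big)=-i\sqrt3\sum_w\chi(X'(w)).$$
The last sum is $3\varepsilon(X')$. By Poisson summation, the Weyl element therefore multiplies $\theta^1$ by a scalar. So $\Gamma$ acts on $\theta^1$ by a character. This character is trivial, because the conjugates of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ generate $\Gamma$. ∎

From now on we use the mixed model
$$\Phi(\xi,\eta_1,\nu)=\int_{\mathbb R}\varphi(A,\nu,\xi)\,e(-A\eta_1/3)\,dA.$$
In this model, the value of $(g_\tau,h_{x,r})\Phi$ at $(\xi,\eta_1,\nu)$ is
$$\sqrt v\,r\;e\Big(\frac{uN\nu+(\xi u+\eta_1)(\mathrm{tr}(\bar\nu x)+\xi Nx)}3\Big)\,\Phi\Big(\sqrt v\,r\xi,\ \frac{r(\xi u+\eta_1)}{\sqrt v},\ \sqrt v\,(\nu+\xi x)\Big).\tag{2.2}$$
Poisson summation in $A$ gives $\theta^1(\Phi)=\sum\varepsilon^\sharp(c,d,\nu)\,\Phi(c,d,\nu)$. Here $\varepsilon^\sharp$ is supported on $\mathbb Z\times\mathbb Z\times\mathcal O$, where it equals
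$$\varepsilon^\sharp(c,d,\nu)=\begin{cases}\frac i{\sqrt3}\,\chi(d)\,\mathbf 1_{\mathfrak p}(\nu)&\text{if }3\mid c,\\[3pt]\frac13\,\chi(c)\,e(cd\,N\nu/3)&\text{if }3\nmid c.\end{cases}\tag{2.3}$$

Put $\eta_2=\nu$, $\eta_3=\bar\nu$ and $\partial_i=\partial/\partial\eta_i$. The standard basis of the Lie algebra of the first factor acts by
$$\mathsf e_1=\xi\partial_1+\tfrac{2\pi i}3\eta_2\eta_3,\qquad\mathsf h_1=\xi\partial_\xi-\eta_1\partial_1+\eta_2\partial_2+\eta_3\partial_3+1,\qquad\mathsf f_1=\eta_1\partial_\xi-\tfrac3{2\pi i}\partial_2\partial_3.\tag{2.4}$$
The two copies of $\mathfrak{sl}_2$ in the complexified Lie algebra of $SL_2(\mathbb C)$ act by the same formulas with the indices permuted cyclically. The operator
$$\Delta=-\tfrac14\big(\mathsf h_1^2+2\mathsf e_1\mathsf f_1+2\mathsf f_1\mathsf e_1\big)$$
commutes with $G\times SL_2(\mathbb C)$ and induces the positive Laplacian in $\tau$.

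We write $g\Phi=(g,g)\Phi$ for the diagonal action of $G$. Define real coordinates $(\xi,\eta,a,b)$ by
$$\eta_1=\eta+a+b,\qquad\eta_2=\eta+\omega a+\omega^2b,\qquad\eta_3=\eta+\omega^2a+\omega b.\tag{2.5}$$
Summing (2.4) over the three indices, we see that the Lie algebra $\mathfrak g$ of the diagonal acts by
$$\begin{aligned}\mathsf e&=\xi\partial_\eta+2\pi i\,(\eta^2-ab),\\ \mathsf h&=3\xi\partial_\xi+\eta\partial_\eta+a\partial_a+b\partial_b+3,\\ \mathsf f&=3\eta\partial_\xi-\tfrac1{2\pi i}(\partial_\eta^2-\partial_a\partial_b).\end{aligned}\tag{2.6}$$
The variables $(\xi,\eta)$ and $(a,b)$ separate. The second pair carries the Weil representation of a hyperbolic plane. Its orthogonal group commutes with $G$, and it contains the interchange $\sigma$ of $a$ and $b$ as well as the dilations
$$\Phi^\ell(\xi,\eta,a,b)=\Phi(\xi,\eta,e^\ell a,e^{-\ell}b).$$
The dilations are generated by $D=a\partial_a-b\partial_b$.

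The function $(A+c)\exp(-\frac\pi3(A^2+c^2+2N\nu))$ on $V$ is invariant under $SO(2)\times SU(2)$. In the mixed model it becomes $\Phi_0=\Phi_++\Phi_-$, where
$$\Phi_+=\sqrt3\,(\xi-i\eta)\,\mathcal G,\qquad\Phi_-=-i\sqrt3\,(a+b)\,\mathcal G,\qquad\mathcal G=e^{-\pi(\xi^2/3+\eta^2+a^2+b^2)}.\tag{2.7}$$
Both $\Phi_+$ and $\Phi_-$ are odd, fixed by $\sigma$, and killed by $\mathsf e-\mathsf f$.

Finally, we apply a Hecke operator at $3$ in the second variable. Put
$$\theta(\Phi)=\theta^1\big((1,h_{0,3})\Phi\big)+\sum_{k=0}^2\theta^1\big((1,h_{k/3,1/3})\Phi\big),\qquad I(\Phi)=\int_{\Gamma\backslash G}\theta(g\Phi)\,dg,\tag{2.8}$$
where $dg$ induces $d\mu$ on $\Gamma\backslash\mathfrak H$. The distribution $\theta$ is invariant under $\Gamma\times\Gamma$. In the mixed model it is a sum over a rational lattice with odd periodic coefficients, so the origin does not contribute. By (2.2), $\theta(g\Phi)$ then decays rapidly in the cusp. Hence $I$ is a $G$-invariant tempered distribution. It is also $\sigma$-invariant, since $\sigma$ is the map $\nu\mapsto\bar\nu$.

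## §3. Archimedean orbital integrals

For $\xi\ne0$ let
$$W_\Phi(\xi,n)=\iint\Phi(\xi,\eta,0,b)\,e\Big(\frac{\eta^3}{3\xi}-nb\Big)\,d\eta\,db.$$
This decays rapidly in $(\xi,n)$, and $W_{\mathsf e\Phi}=0$ by (2.6). For $z=x+iy$ we have
$$W_{g_z\Phi}(\xi,n)=y^{1/2}\,W_\Phi(\xi y^{3/2},ny^{-1/2}).$$
Hence, for $\kappa\ne0$,
$$O_\Phi(\kappa)=\int_{SO(2)}\int_0^\infty W_{k\Phi}\big(|\kappa|y^{3/2},\ \mathrm{sgn}(\kappa)\,y^{-1/2}\big)\,y^{-3/2}\,dy\,dk\tag{3.1}$$
is an absolutely convergent integral over the quotient of $G$ by its upper unipotent subgroup. Here $dk$ has mass one. Thus $\Phi\mapsto O_\Phi(\kappa)$ is a $G$-invariant tempered distribution. A change of variables gives
$$O_{\Phi^\ell}(\kappa)=O_\Phi(e^{3\ell}\kappa),\qquad O_{D\Phi}=3\kappa\partial_\kappa O_\Phi.\tag{3.2}$$

**Lemma 3.1.** *Let $\mathcal K(\kappa)=2\sqrt\kappa\,K_{1/3}(\frac{4\pi}3\sqrt\kappa)$. Then*
$$O_{\Phi_+}(\kappa)=\mathcal K(|\kappa|),\qquad O_{\Phi_-}(\kappa)=-\mathrm{sgn}(\kappa)\,\mathcal K(|\kappa|).$$

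*Proof.* Let $\xi>0$ and $Z=\pi\xi^2/6$. Move the $\eta$-integral to the line $\eta=\xi(s-i)/2$, $s\in\mathbb R$. The Airy integrals
$$\int_{\mathbb R}e^{\frac{3iZ}2(s+s^3/3)}\,ds=\tfrac2{\sqrt3}K_{1/3}(Z),\qquad\int_{\mathbb R}(-is)\,e^{\frac{3iZ}2(s+s^3/3)}\,ds=\tfrac2{\sqrt3}K_{2/3}(Z)$$
then give
$$W_{\Phi_+}(\xi,n)=\tfrac12\xi^2e^{-Z-\pi n^2}\big(K_{1/3}(Z)+K_{2/3}(Z)\big),\qquad W_{\Phi_-}(\xi,n)=-n\xi\,e^{-Z-\pi n^2}K_{1/3}(Z).$$
The first is even in $n$ and the second is odd, so it suffices to treat $\kappa>0$.

For $\Phi=\Phi_\pm$ and $\mathrm{Re}\,s>0$,
$$\int_0^\infty O_\Phi(\kappa)\,\kappa^{s-1}d\kappa=2\int_0^\infty\!\!\int_0^\infty W_\Phi(\xi,n)\,\xi^{s-1}n^{3s}\,d\xi\,dn.$$
We evaluate this by means of
$$\int_0^\infty e^{-Z}K_\nu(Z)\,Z^{s-1}dZ=\sqrt\pi\;\frac{\Gamma(s+\nu)\,\Gamma(s-\nu)}{2^s\,\Gamma(s+\frac12)}\tag{3.3}$$
and the triplication formula. For both $\Phi_+$ and $-\Phi_-$ the result is
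$$\frac3{4\pi^2}\Big(\frac9{\pi^2}\Big)^s\,\Gamma(\tfrac s2+\tfrac16)\Gamma(\tfrac s2+\tfrac13)\Gamma(\tfrac s2+\tfrac23)\Gamma(\tfrac s2+\tfrac56)=\frac3{2\pi}\Big(\frac9{4\pi^2}\Big)^s\,\Gamma(s+\tfrac13)\Gamma(s+\tfrac23).$$
This is the Mellin transform of $\mathcal K$. ∎

Bessel's equation takes the form
$$(3\kappa\partial_\kappa-1)(3\kappa\partial_\kappa-2)\,\mathcal K=4\pi^2\kappa\,\mathcal K.\tag{3.4}$$

Write $\Phi\equiv\Phi'$ if $\Phi-\Phi'$ is a finite sum of $\mathfrak g$-derivatives of Schwartz functions. The next lemma is proved in the appendix.

**Lemma 3.2.** *The operator*
$$R=6\pi i\,a^3\partial_\xi+3a^2\partial_\eta\partial_b+3a\eta\,\partial_b^2-\tfrac1{2\pi i}\,\xi\partial_b^3$$
*commutes with $G$ and satisfies $[D,R]=3R$. For every $\Phi$,*
$$9\,\Delta\Phi\equiv(2D^2+4-R-\sigma R\sigma)\,\Phi.$$

Only the last term of $R$ survives at $a=0$. Therefore $W_{R\Phi}(\xi,n)=4\pi^2\xi n^3\,W_\Phi(\xi,n)$, and
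$$O_{R\Phi}(\kappa)=4\pi^2\kappa\,O_\Phi(\kappa).\tag{3.5}$$

**Lemma 3.3.** $\ R\Phi_0\equiv-(D-1)(D-2)\Phi_0.$

*Proof.* Let $\mathcal S$ be the space of polynomials times $\mathcal G$, and let $\mathcal S_d$ be the subspace where the polynomial has degree at most $d$. The difference of the two sides lies in $\mathcal S_5$. By Lemma 3.1, $O_{\Phi_0}$ is supported on $\kappa<0$. So (3.2), (3.4) and (3.5) show that all orbital integrals of the difference vanish. It remains to prove that $\Phi\mapsto O_\Phi$ is injective on the image of $\mathcal S_5$ in $\mathcal S/\mathfrak g\mathcal S$.

The six vectors $D^k\Phi_\pm$, $0\le k\le2$, lie in $\mathcal S_5$, and their orbital integrals are linearly independent by Lemma 3.1. It is therefore enough to show that the image has dimension at most $6$.

Up to terms of lower degree, $\mathsf h$ and $\mathsf e$ act on the polynomial by multiplication by
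$$-2\pi(\xi^2+\eta^2+a^2+b^2)\qquad\text{and}\qquad-2\pi(\xi\eta-i\eta^2+iab).$$
We may thus eliminate $(a\pm b)^2$. Modulo $\mathfrak g\mathcal S+\mathcal S_{d-1}$, the space $\mathcal S_d$ is then spanned by the monomials of degree $d$
$$(\xi+3i\eta)^p\,(\xi-i\eta)^q\,(a-b)^k\,(a+b)^l\,\mathcal G,\qquad k,l\in\{0,1\}.$$
Up to terms of lower degree, $\mathsf e-\mathsf f$ acts on the polynomial by
$$\xi\partial_\eta-3\eta\partial_\xi+2i\eta\partial_\eta-i(a\partial_b+b\partial_a)+i.$$
This multiplies the displayed monomial by $i(1+3p-q+k-l)$. So only the monomials with $q=1+3p+k-l$ are needed. Their degree is $4p+2k+1$, and exactly six of them have degree at most $5$. ∎

We can now express powers of $\Delta$ in terms of dilations. Define polynomials $p_n$ by
$$p_n(\tfrac14+t^2)=\frac1{(2n)!}\prod_{k=0}^{n-1}\big(t^2+(2k+\tfrac16)^2\big).$$
Then
$$w_T(t)=\sum_{n\ge0}p_n(\tfrac14+t^2)\,(1-T^{-2})^n.\tag{3.6}$$

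**Proposition 3.4.** *Put $q=\tanh(3\ell/2)$ and $Y(q)=(1-q^2)^{-1/3}\,I(\Phi_0^\ell)$. The coefficient of $q^{2n}$ in the Taylor series of $Y$ at $0$ is $I(p_n(\Delta)\Phi_0)$.*

*Proof.* For any $G$-invariant tempered distribution $I'$, let $J_{I'}(\ell)=I'(\Phi_0^\ell)$. Write $\partial=d/d\ell$. Since $R(\Phi^\ell)=e^{-3\ell}(R\Phi)^\ell$, Lemma 3.3 and its conjugate by $\sigma$ give
$$I'(R\,\Phi_0^\ell)=-e^{-3\ell}(\partial-1)(\partial-2)J_{I'},\qquad I'(\sigma R\sigma\,\Phi_0^\ell)=-e^{3\ell}(\partial+1)(\partial+2)J_{I'}.$$
By Lemma 3.2 we obtain $J_{I'\circ\Delta}=\mathcal LJ_{I'}$, where
$$\mathcal L=\tfrac19\big(e^{-3\ell}(\partial-1)(\partial-2)+e^{3\ell}(\partial+1)(\partial+2)+2\partial^2+4\big)=(1-q^2)\,\partial_q^2+\frac8{9(1-q^2)}.$$
The distribution $I'\circ\Delta$ is again invariant. Hence $I(p(\Delta)\Phi_0)=(p(\mathcal L)J_I)(0)$ for every polynomial $p$.

Conjugation by $(1-q^2)^{1/3}$ turns $\mathcal L$ into
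$$\mathcal L'=(1-q^2)\,\partial_q^2-\tfrac43\,q\,\partial_q+\tfrac29.$$
If $y_n(\cdot)$ denotes the coefficient of $q^{2n}$, then for any smooth function $Y$,
$$(2n+1)(2n+2)\,y_{n+1}(Y)=y_n\big((\mathcal L'-\tfrac14+(2n+\tfrac16)^2)\,Y\big).$$
By induction, $y_n(Y)=(p_n(\mathcal L')Y)(0)$. ∎

## §4. Unfolding the theta integral

For rational $c\ne0$ and $n$, let $M(c,n)$ be the mean value of the periodic function
$$m\mapsto e\Big(-\frac{m^3}{3c}-nm\Big)$$
on $\mathbb Z$. For $0\ne c\in\frac13\mathbb Z$, put
$$s(c,n)=\begin{cases}\chi(3c)&\text{if }\mathrm{ord}_3\,c=-1\text{ and }n\in\mathbb Z,\\ \chi(c/3)&\text{if }\mathrm{ord}_3\,c=1\text{ and }3n\in\mathbb Z,\\ -\chi(9n)&\text{if }\mathrm{ord}_3\,c\ge2.\end{cases}\tag{4.1}$$
In all other cases put $s(c,n)=0$. For $\kappa\neq0$ let
$$\mathfrak a(\kappa)=\frac23\sum_{c>0,\ cn^3=\kappa}\frac{s(c,n)\,M(c,n)}{|n|}.\tag{4.2}$$
This function is supported on $\frac1{81}\mathbb Z$ and is $O(1+|\kappa|)$.

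**Lemma 4.1.** *There is a constant $C_0$ such that, for all real $\ell$,*
$$\begin{aligned}I(\Phi_+^\ell)&=C_0\,e^\ell+\sum_\kappa\mathfrak a(\kappa)\,\mathcal K(e^{3\ell}|\kappa|),\\ I(\Phi_-^\ell)&=\frac2{3\sqrt3}\,e^\ell-\sum_\kappa\mathrm{sgn}(\kappa)\,\mathfrak a(\kappa)\,\mathcal K(e^{3\ell}|\kappa|).\end{aligned}$$

*Proof.* Let $\Phi=\Phi_\pm^\ell$ and $\hat\Phi(\xi,\eta,a,n)=\int\Phi(\xi,\eta,a,b)\,e(-nb)\,db$. Poisson summation in $b$ writes $\theta=\sum\theta_{(a,n)}$. Here $(a,n)$ runs over a lattice in $\mathbb Q^2$, and $\theta_{(a,n)}(\Phi)$ involves only the values $\hat\Phi(\cdot,\cdot,a,n)$.

By (2.6), $\mathsf e$ and $\mathsf f$ act in the variables $(a,n)$ as $a\partial_n$ and $n\partial_a$. Thus $G$ acts linearly on them. Since $\theta$ is $\Gamma$-invariant, comparing supports gives $\theta_{(a,n)}(\gamma\Phi)=\theta_{(a,n)\gamma}(\Phi)$ for $\gamma\in\Gamma$. Therefore
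$$I(\Phi)=\int_{\Gamma\backslash G}\theta_{(0,0)}(g\Phi)\,dg+\int_0^\infty\!\!\int_0^1\sum_{n\ne0}\theta_{(0,n)}(g_z\Phi)\,\frac{dx\,dy}{y^2}.\tag{4.3}$$
To justify the unfolding, note that
$$g_z\Phi(\xi,\eta,0,b)=y^{3/2}\,e\Big(\frac{(\eta+\xi x)^3-\eta^3}{3\xi}\Big)\,\Phi\big(\xi y^{3/2},(\eta+\xi x)\sqrt y,0,b\sqrt y\big),\tag{4.5}$$
where the phase is $e(x\eta^2)$ for $\xi=0$. The last integrand in (4.3) decays rapidly as $y\to0$, because $n\neq0$. As $y\to\infty$, the terms with $(\xi,\eta)\ne(0,0)$ decay rapidly. On the line $\xi=\eta=a=0$ the coefficients of $\theta$ are odd in $b$. So neither $n=0$ nor $b=0$ contributes there, and this part also decays rapidly.

The first term of (4.3) depends only on $\hat\Phi(\cdot,\cdot,0,0)$. It is therefore of the form $C_0e^\ell$ for $\Phi_+^\ell$, and it is zero for $\Phi_-^\ell$.

We turn to the second term. By Lemma 2.1, the three summands indexed by $k$ in (2.8) are diagonal translates, by $x\mapsto x+k$, of the one with $k=0$. So we may replace them by three times that summand, provided that we replace $\int_0^1dx$ by the mean value over $x\in\mathbb R$. By (2.2), the coefficient at $(\xi,\eta_1,\nu)=(c,d,\nu)$ then becomes
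$$3\,\varepsilon^\sharp(c/3,d/3,\nu)+\varepsilon^\sharp(3c,3d,\nu).$$
At $(\xi,\eta,a,b)=(c,m,0,b)$ we have $d=m+b$ and $\nu=m+\omega^2b$. The condition $\nu\in\mathcal O$ says that $m,b\in\mathbb Z$, and then $\nu\equiv d\bmod\mathfrak p$. By (2.3), the coefficient is supported on $c\in\frac13\mathbb Z$, where it equals
$$\tfrac13\chi(3c),\qquad0,\qquad\chi(c/3)\,\mathbf 1_{3\mathbb Z}(d),\qquad i\sqrt3\,\chi(d/3)$$
for $\mathrm{ord}_3\,c=-1$, $0$, $1$ and $\ge2$ respectively.

Suppose that $c\ne0$. The mean value over $b\in\mathbb Z$ of this coefficient times $e(nb)$ is $\frac13s(c,n)\,e(-nm)$. Inserting (4.5), summing over $m$ and averaging over $x$, we find that the pair $(c,n)$ contributes
$$\tfrac13\,s(c,n)\,M(c,n)\int_0^\infty W_\Phi(cy^{3/2},ny^{-1/2})\,y^{-3/2}\,dy.$$
For $c>0$ the integral is $|n|^{-1}O_\Phi(cn^3)$. The pair $(-c,-n)$ gives the same contribution, since $s$ and $\Phi$ are odd. Lemma 3.1 and (3.2) now yield the stated sums over $\kappa$.

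For $c=0$, only $m=0$ survives the average over $x$. The contribution is
$$i\sqrt3\int_0^\infty\sum_{k\in\mathbb Z}\chi(k)\,\Phi(0,0,0,3k\sqrt y)\,y^{-1/2}\,dy.$$
This is zero for $\Phi_+^\ell$. For $\Phi_-^\ell$ it is
$$18\,e^{-\ell}\int_0^\infty\sum_{k\ge1}\chi(k)\,k\,e^{-9\pi e^{-2\ell}k^2y}\,dy=\frac2\pi\,L(1,\chi)\,e^\ell=\frac2{3\sqrt3}\,e^\ell.\qquad∎$$

**Lemma 4.2.** *If $\kappa>0$, then $\mathfrak a(\kappa)=0$.*

*Proof.* Let $c\in\frac13\mathbb Z$ and $n\in\frac19\mathbb Z$, and let $p$ be a prime. Suppose either that $p\ne3$ and $\mathrm{ord}_p\,c\ge3$, or that $p=3$, $9\mid c$ and $cn\in3\mathbb Z$. Shift $m$ by $27c/p$ in the first case and by $c/3$ in the second. The shift preserves $m\bmod p$, and it multiplies the function defining $M(c,n)$ by $e(-27m^2/p)$, respectively $e(-m^2/3)$. So only multiples of $p$ contribute to the mean, and
$$M(c,n)=p^{-1}M(c/p^3,pn).\tag{4.6}$$

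Write $\kappa=3^vk_1k^3$, where $v\ge-4$, the positive integers $k_1$ and $k$ are prime to $3$, and $k_1$ is cube free. The pairs in (4.2) have the form
$$(c,n)=(3^ik_1d^3,\ 3^jk/d),\qquad d\mid k,\quad i+3j=v.$$
By (4.6), $M(c,n)/n$ has the same value for all pairs with $s(c,n)\ne0$. This value is $M(c_0,n_0)/n_0$, where $(c_0,n_0)$ is the pair with $d=1$ and with $i\in\{-1,0,1\}$ if $v\ge-3$, or $i=2$ if $v=-4$.

If $\chi(k_1)=-1$, some prime $p\equiv2\bmod3$ divides $k_1$ exactly once. Cubing permutes $\mathbb Z/p$, so $M(c_0,n_0)=0$ by the Chinese remainder theorem. We may therefore assume that $\chi(k_1)=1$.

Suppose that $v\ge-2$ and $3\nmid v$. For each $d$ there is one pair from the first two lines of (4.1) and one from the third. The sum of the $s(c,n)$ is then
$$\sum_{d\mid k}\big(\chi(d)-\chi(k/d)\big)=0.$$

Suppose that $v=-4$ or $3\mid v$. Only the third line of (4.1) occurs, and the sum of the $s(c,n)$ is $-\sum_{d\mid k}\chi(d)$. This vanishes if $\chi(k)=-1$, so assume that $\chi(k)=1$. For $v=-4$ we have $(c_0,n_0)=(9k_1,k/9)$, and shifting $m$ by $3k_1$ multiplies the function by $e(-(m^2+1)/3)\ne1$. For $3\mid v$ we have $(c_0,n_0)=(k_1,3^jk)$ with $j\ge-1$, and shifting $m$ by $k_1$ multiplies it by $e(-1/3)$ or $e(-2/3)$. In both cases $M(c_0,n_0)=0$. ∎

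**Proposition 4.3.** *The function $I(\Phi_0^\ell)$ is even in $\ell$, and*
$$I(\Phi_0^\ell)=\frac4{3\sqrt3}\,e^\ell+2\sum_{\kappa>0}\mathfrak a(-\kappa)\,\mathcal K(e^{3\ell}\kappa).$$

*Proof.* We have $\sigma(\Phi_\pm^\ell)=\Phi_\pm^{-\ell}$, and $I$ is $\sigma$-invariant. So both functions $I(\Phi_\pm^\ell)$ are even. By Lemmas 4.1 and 4.2, their difference is $(C_0-\frac2{3\sqrt3})\,e^\ell$. This forces $C_0=\frac2{3\sqrt3}$. Now add the two formulas of Lemma 4.1. ∎

## §5. The spectral expansion

**Proposition 5.1.** *There are constants $C_1$, $C_2$ and a function $\mathcal E$ on $\mathbb R$ such that, for every polynomial $p$,*
$$I(p(\Delta)\Phi_0)=12\sum_j\lambda_j(3)\,\mathcal P_j\,p(\tfrac14+t_j^2)+\int_{\mathbb R}\mathcal E(t)\,p(\tfrac14+t^2)\,dt+C_1\,p(0)+C_2\,p(\tfrac29).$$
*Moreover,*
$$\mathcal E(t)\ll(1+|t|)^{-1/2+\epsilon}\,e^{-\pi|t|/2}\,\big|\zeta(\tfrac12+it)^2\,\zeta(\tfrac12+3it)\,L(\tfrac12+it,\chi)\big|.\tag{5.1}$$

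*Proof.* For $\tau,z\in\mathfrak H$ let $\Theta(\tau,z)=\theta^1((g_\tau,g_z)\Phi_0)$. This is $\Gamma$-invariant in each variable. For fixed $z$ it decays rapidly as $\mathrm{Im}\,\tau\to\infty$, by (2.1). Let
$$T_3F(z)=F(3z)+\sum_{k=0}^2F\Big(\frac{z+k}3\Big).$$
Then $I(p(\Delta)\Phi_0)$ is obtained by applying $p(\Delta)$ to $\Theta$ in $\tau$, applying $T_3$ in $z$, and integrating over $\tau=z$.

We first compute the lifts $\Lambda(f)(z)=\int_{\Gamma\backslash\mathfrak H}\Theta(\tau,z)f(\tau)\,d\mu(\tau)$, by the method of [1] and [2]. By (2.4), the first factor $G$ acts linearly on $(\xi,\eta_1)$. As in Lemma 4.1, $\Theta$ is therefore the Poincaré series in $\tau$ formed from its terms with $c=0$. By (2.2) and (2.3), with $\nu=\sqrt{-3}\,\bar\beta$, these terms sum to
$$2y^2\sum_{d\ge1}\chi(d)\,d\;e^{-\pi d^2y^2/3v}\sum_{\beta\in\mathcal O}e(\tau N\beta)\,e\Big(\mathrm{tr}\,\frac{d\beta x}{\sqrt{-3}}\Big).$$
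This decays rapidly both as $v\to0$ and as $v\to\infty$, so we may unfold. Taking Mellin transforms in $B$ and using (3.3), one checks that
$$\int_0^\infty v^{-3/2}e^{-\alpha v-B/v}K_{it}(\alpha v)\,dv=2\sqrt{\pi/B}\;K_{2it}\big(2\sqrt{2\alpha B}\big).$$
Comparing with (1.1), we obtain
$$\Lambda(f_j)=4\sqrt3\,\rho_j(-1)\,F_j.\tag{5.2}$$

The same calculation shows that $\Lambda(1)$ is constant. For the Eisenstein series $E_s$ with $s=\frac12+it$, whose constant term is $v^s+\phi(s)v^{1-s}$, it gives
$$\Lambda(E_s)=B(s)\,y^{2s}+\phi(s)B(1-s)\,y^{2-2s}+\frac{8\sqrt3}{\zeta^*(2s)}\,F_s.\tag{5.3}$$
Here $\zeta^*$ is the completed zeta function. The function $F_s$ is given by (1.1), with $t$ in place of $t_j$ and $\sum_{d\mid n}(n/d^2)^{it}$ in place of $\lambda_j(n)$. The function
$$B(s)=2\int_0^\infty\sum_{d\ge1}\chi(d)\,d\,e^{-\pi d^2/3v}\,v^{s-2}\,dv$$
is entire and decays rapidly in vertical strips.

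Now expand $\Theta$ spectrally in $\tau$, and integrate over the fundamental domain truncated at height $H$. For $0<\delta<\pi/2$ one has $|K_{2it}(y)|\le e^{-2\delta|t|}K_0(y\cos\delta)$. Taking $\delta$ close to $\pi/2$, we see that the cuspidal part converges uniformly. The operator $T_3$ is self-adjoint, with eigenvalue $\sqrt3\,\lambda_j(3)$ on $f_j$. So, by (5.2), the cuspidal part tends to the stated sum over $j$ as $H\to\infty$. The constant function contributes a multiple of $p(0)$.

The continuous part is
$$\frac1{4\pi}\int_{\mathbb R}p(\tfrac14+t^2)\int_{y\le H}T_3\Lambda(E_s)\cdot E_{1-s}\;d\mu\;dt.$$
By Zagier's form of the Rankin–Selberg method [22] and the same bound for $K_{2it}$, the inner integral is
$$4\pi\,\mathcal E(t)+b_H(s)+b_H(1-s)+O(e^{-|t|}H^{-1}).$$
Here
$$b_H(s)=(3^{2s}+3^{1-2s})\,B(s)\,\Big(\frac{H^s}s+\phi(1-s)\,\frac{H^{3s-1}}{3s-1}\Big),$$
and $4\pi\mathcal E(t)$ is the value at $s'=1-s$ of the analytic continuation of
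$$\frac{8\sqrt3}{\zeta^*(2s)}\int_0^\infty\!\!\int_0^1T_3F_s(z)\,y^{s'-2}\,dx\,dy.$$
Only $\beta\in\mathbb Z$ contributes to the constant term of $F_s$ on $\mathfrak H$. The double integral is therefore
$$\frac{3^{s'}+3^{1-s'}}2\Big(\frac{\sqrt3}{2\pi}\Big)^{s'}\Gamma(\tfrac{s'}2+it)\,\Gamma(\tfrac{s'}2-it)\;\frac{L(s',\chi)\,\zeta(s')\,\zeta(s'+2it)\,\zeta(s'-2it)}{\zeta(2s')}.$$
Stirling's formula and the bound $\zeta(1+2it)^{-1}\ll(1+|t|)^\epsilon$ give (5.1).

The terms $b_H(s)$ and $b_H(1-s)$ have the same integral. Move the first summand of $b_H(s)$ to $\mathrm{Re}\,s=-\frac12$ and the second to $\mathrm{Re}\,s=\frac14$. This is allowed because $\phi(1-s)=\zeta^*(2s)/\zeta^*(2-2s)$ is holomorphic and of polynomial growth for $\frac14\le\mathrm{Re}\,s\le\frac12$. The residues at $s=0$ and $s=\frac13$ are fixed multiples of $p(0)$ and $p(\frac29)$. The shifted integrals tend to $0$ as $H\to\infty$. ∎

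## §6. Proof of the theorems

We need two bounds for $w_T$. For real $t$, all terms of (3.6) are positive. Gauss's evaluation of ${}_2F_1$ at $1$ gives
$$0<w_T(t)\le\frac{\Gamma(\frac12)\,\Gamma(\frac13)}{|\Gamma(\frac5{12}+\frac{it}2)|^2}\ll(1+|t|)^{1/6}\,e^{\pi|t|/2}.\tag{6.1}$$
Put $q=\sqrt{1-T^{-2}}$. If $2k+\frac16$ is replaced by $2k+1$ in the definition of $p_n$, the series (3.6) becomes that of $T\cosh(t\arcsin q)$. Hence also
$$w_T(t)\le T\,e^{(\pi/2-1/T)|t|}.\tag{6.2}$$

*Proof of Theorem B.* The series in Proposition 4.3 is holomorphic for $|\mathrm{Im}(3\ell/2)|<\pi/2$. The disc $|q|<1$ corresponds to $|\mathrm{Im}(3\ell/2)|<\pi/4$. So the function $Y$ of Proposition 3.4 is even and holomorphic in this disc. Choosing $\ell\ge0$ with $\cosh(3\ell/2)=T$, we obtain
$$\sum_{n\ge0}I(p_n(\Delta)\Phi_0)\,(1-T^{-2})^n=T^{2/3}\,I(\Phi_0^\ell)=\frac{4\cdot2^{2/3}}{3\sqrt3}\,T^{4/3}+O(1).\tag{6.3}$$
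The last step uses $e^\ell=(2T)^{2/3}(1+O(T^{-2}))$ and the exponential decay of $\mathcal K$.

Insert Proposition 5.1 on the left. By Proposition 1.1, (5.1) and (6.2), the resulting sums and integrals converge absolutely, so we may sum over $n$ first. The left side of (6.3) becomes
$$12\sum_j\lambda_j(3)\,\mathcal P_j\,w_T(t_j)+\int_{\mathbb R}\mathcal E(t)\,w_T(t)\,dt+C_1\,w_T(i/2)+C_2\,w_T(i/6).$$
The last two terms are bounded, since the hypergeometric series converges absolutely at $1$. By (5.1), (6.1) and (6.2), the integral is
$$\ll1+\int_0^{T^{1+\epsilon}}(1+t)^{-1/3+\epsilon}\,\big|\zeta(\tfrac12+it)^2\,\zeta(\tfrac12+3it)\,L(\tfrac12+it,\chi)\big|\,dt.$$
By Hölder's inequality and the classical fourth moment bounds for $\zeta(s)$ and $L(s,\chi)$, this is $O(T^{2/3+\epsilon})$, with a new $\epsilon$. Division by $12$ gives the theorem. ∎

*Proof of Theorem A.* Let $\mathcal N$ be the set of $j$ with $t_j\le T$ and $L_j\ne0$. Apply Theorem B with $T^{1-\epsilon}$ in place of $T$. By (6.2), the terms with $t_j>T$ are negligible. The $\lambda_j(3)$ are bounded, so Proposition 1.1 and (6.1) give
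$$T^{4/3-\epsilon}\ll_\epsilon\sum_{j\in\mathcal N}t_j^{-1/3}\,|L_j|^{1/2}\tag{6.4}$$
for every $\epsilon>0$. We use the moment bounds
$$\sum_{t_j\le T}|L(\tfrac12,f_j)|^{12}\ll T^{4+\epsilon},\qquad\sum_{t_j\le T}|L(\tfrac12,f_j\otimes\chi)|^4\ll T^{2+\epsilon}.\tag{6.5}$$
The first is Jutila's theorem [12]. The second is the standard consequence of the approximate functional equation and the spectral large sieve [11].

Apply (1.4) to the symmetric cube in (6.4), and then Hölder's inequality with exponents $24$, $8$ and $\frac65$. This gives
$$T^{4/3-\epsilon}\ll T^{1/6}\cdot T^{4/24}\cdot T^{2/8}\cdot|\mathcal N|^{5/6}.$$
Hence $|\mathcal N|\gg T^{9/10-\epsilon}$.

For $j\in\mathcal N$, the central value of (0.2) is nonzero. The form $f_j$ is even, since $L(\frac12,f_j)\ne0$. For even forms, Watson's formula [21] states that the square of (0.1) is a positive absolute constant times
$$\frac{L^*(\frac12,f_j\otimes f_j\otimes f_j)}{L^*(1,\mathrm{Ad}\,f_j)^3},\tag{6.6}$$
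where $L^*$ denotes the completed $L$-function. So the third moment is nonzero. ∎

**Remark 6.1.** The argument also bounds the third moments from below. The first moment asymptotic of [9] gives $\sum_{t_j\le T}L(\frac12,\mathrm{Sym}^3f_j)\ll T^{2+\epsilon}$, the terms being nonnegative. With (6.5), this yields
$$\sum_{t_j\le T}t_j^{-2/3}\,L(\tfrac12,\mathrm{Sym}^3f_j)^{1/2}\,|L(\tfrac12,f_j\otimes\chi)|\ll T^{4/3+\epsilon}.$$
The gamma factors in (6.6) are $\asymp t_j^{-2}$, and $L(1,\mathrm{Ad}\,f_j)\ll t_j^\epsilon$. Cauchy's inequality applied to (6.4) therefore gives
$$\sum_{t_j\le T}t_j\,\Big|\int_{\Gamma\backslash\mathfrak H}f_j^3\,d\mu\Big|\gg T^{4/3-\epsilon}.$$
The expected order of magnitude, both here and in Theorem A, is $T^{2+o(1)}$. Our method does not reach it.

**Remark 6.2.** The function $K_{1/3}$ and the constant $\frac89$ in §3 are those of Patterson's cubic theta function [19]. The constant $C_0$ is closely related to the main term in his asymptotic formula for sums of cubic exponential sums [20]. Neither result is needed above, since the symmetry $\sigma$ determines $C_0$.

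The Hecke operator at $3$ is essential. If $\theta$ is replaced by $\theta^1$ in §4, then (2.3) shows that the terms with $c=0$ or $n=0$ vanish, and there is no main term.

## Appendix: The Casimir operator

*Proof of Lemma 3.2.* We apply the automorphism of the algebra of polynomial differential operators which divides each coordinate by $\sqrt{2\pi i}$ and multiplies each derivative by $\sqrt{2\pi i}$. This replaces $2\pi i$ by $1$ in (2.4), (2.6) and $R$, and it fixes $D$.

For triples of operators $\mathbf x=(\mathsf e,\mathsf h,\mathsf f)$ and $\mathbf y=(\mathsf e',\mathsf h',\mathsf f')$, put
$$C(\mathbf x,\mathbf y)=\mathsf h\mathsf h'+2\mathsf e\mathsf f'+2\mathsf f\mathsf e',\qquad\{\mathbf x,\mathbf y\}=C(\mathbf x,\mathbf y)+C(\mathbf y,\mathbf x).$$
Let $\Omega=-4\Delta$. With $\delta=\xi\partial_\xi$ and $n_i=\eta_i\partial_i$, expansion of (2.4) gives
$$\Omega=\delta^2+4\delta-1+2\delta\sum_in_i+\sum_in_i^2-2\sum_{i<k}n_in_k+\tfrac43\,\eta_1\eta_2\eta_3\,\partial_\xi-12\,\xi\,\partial_1\partial_2\partial_3.\tag{A.1}$$
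This is invariant under the cyclic permutation $(a,b)\mapsto(\omega a,\omega^2b)$ of the $\eta_i$. Hence only weights divisible by $3$ occur when $\Omega$ is decomposed under $\mathrm{ad}\,D$.

In the coordinates (2.5),
$$3\,(\mathsf e_1,\mathsf h_1,\mathsf f_1)=\mathbf x'+\mathbf x''+\mathbf x_1+\mathbf x_{-1}+\mathbf x_2+\mathbf x_{-2},$$
where $\mathbf x_{-k}=\sigma\mathbf x_k\sigma$ and
$$\begin{aligned}\mathbf x'&=\big(\xi\partial_\eta+\eta^2,\ \ 3\xi\partial_\xi+\eta\partial_\eta+2,\ \ 3\eta\partial_\xi-\partial_\eta^2\big),\\ \mathbf x''&=\big(-ab,\ \ a\partial_a+b\partial_b+1,\ \ \partial_a\partial_b\big),\\ \mathbf x_1&=\big(\xi\partial_b-\eta a,\ \ -2a\partial_\eta-2\eta\partial_b,\ \ 3a\partial_\xi+\partial_\eta\partial_b\big),\\ \mathbf x_2&=\big(a^2,\ \ -2a\partial_b,\ \ -\partial_b^2\big).\end{aligned}$$
The triple $\mathbf x_k$ has weight $k$. The weight zero part $\mathbf x_0=\mathbf x'+\mathbf x''$ is the basis (2.6) of $\mathfrak g$. Multiplying out, one finds
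$$\begin{aligned}\{\mathbf x_1,\mathbf x_2\}&=4R,&\{\mathbf x_1,\mathbf x_{-1}\}&=4\,C(\mathbf x',\mathbf x'')-12,\\ \{\mathbf x_2,\mathbf x_{-2}\}&=-4D^2-8,&\qquad C(\mathbf x'',\mathbf x'')&=D^2-1.\end{aligned}$$
Collect the terms of weights $0$ and $\pm3$, and use $C(\mathbf x',\mathbf x'')=C(\mathbf x_0,\mathbf x'')-D^2+1$. The result is
$$9\,\Omega=C(\mathbf x_0,\ \mathbf x_0+4\mathbf x'')+4R+4\,\sigma R\sigma-8D^2-16.\tag{A.2}$$
The first term on the right sends every $\Phi$ to a sum of $\mathfrak g$-derivatives. This proves the congruence. Finally, $4R$ is the weight $3$ component of $9\Omega$. Both $\Omega$ and $D$ commute with $G$, so $R$ does as well. ∎

## References

[1] T. Asai, *On the Doi–Naganuma lifting associated with imaginary quadratic fields*, Nagoya Math. J. 71 (1978).

[2] S. Friedberg, *On Maass wave forms and the imaginary quadratic Doi–Naganuma lifting*, Math. Ann. 263 (1983).

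[3] D. Ginzburg, D. Jiang and S. Rallis, *Nonvanishing of the central critical value of the third symmetric power L-functions*, Forum Math. 13 (2001).

[4] M. Harris and S. Kudla, *On a conjecture of Jacquet*, in Contributions to Automorphic Forms, Geometry, and Number Theory, Johns Hopkins Univ. Press, 2004.

[5] J. Hoffstein, J. Jung and M. Lee, *Non-vanishing of symmetric cube L-functions*, arXiv:2109.10434.

[6] J. Hoffstein and P. Lockhart, *Coefficients of Maass forms and the Siegel zero*, Ann. of Math. 140 (1994).

[7] B. Huang, *The cubic moment of Hecke–Maass cusp forms and moments of L-functions*, arXiv:2207.09756.

[8] B. Huang and L. Li, *Quantum variance for cubic moment of Hecke–Maass cusp forms and Eisenstein series*, arXiv:2510.12322.

[9] B. Huang and A. Södergren, *The first moment of symmetric cube L-functions*, arXiv:2611.32350.

[10] A. Ichino, *Trilinear forms and the central values of triple product L-functions*, Duke Math. J. 145 (2008).

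[11] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[12] M. Jutila, *The twelfth moment of central values of Hecke series*, J. Number Theory 108 (2004).

[13] H. Kim and F. Shahidi, *Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$*, Ann. of Math. 155 (2002).

[14] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

[15] S. Liu, *Nonvanishing of central L-values of Maass forms*, arXiv:1702.07084.

[16] Z. Mao and S. Rallis, *On a cubic lifting*, Israel J. Math. 112 (1999).

[17] Z. Mao and S. Rallis, *Cubic base change for GL(2)*, Canad. J. Math. 52 (2000).

[18] P. Nelson, *The spectral decomposition of $|\theta|^2$*, Math. Z. 298 (2021).

[19] S. J. Patterson, *A cubic analogue of the theta series*, J. Reine Angew. Math. 296 (1977).

[20] S. J. Patterson, *The asymptotic distribution of exponential sums, I*, Experiment. Math. 12 (2003).

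[21] T. Watson, *Rankin triple products and quantum chaos*, thesis, Princeton, 2002; arXiv:0810.0425.

[22] D. Zagier, *The Rankin–Selberg method for automorphic functions which are not of rapid decay*, J. Fac. Sci. Univ. Tokyo 28 (1981).
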